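\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{questions}{Questions}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb{CP}}}
\def\Gt{\widetilde G}
\def\xt{\widetilde x}
\def\m{{\mathbf m}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\even{{\operatorname{even}}}
\def\td{\operatorname{td}}
\def\ch{\operatorname{ch}}
\def\tr{\operatorname{tr}}
\def\Res{\operatorname{Res}}

\begin{document}

\title[Minimal Hamiltonian circle actions of small volume]
{Hamiltonian circle actions with minimal even Betti numbers and small volume}
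\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a non-trivial Hamiltonian circle action on a compact symplectic $2n$-manifold $M$ whose even Betti numbers are those of $\CP^n$. Let $x$ be the positive generator of $H^2(M;\Z)$ modulo torsion.

We prove that the volume of $M$ has an exponential gap. Either $\int_M x^n>2^{(n+1)/4}$, or $M$ has the cohomology ring and Chern classes of $\CP^n$ or of the Grassmannian $\Gt_2(\R^{n+2})$, modulo torsion, and the weights of a linear action. No assumption is made on the fixed set. In particular, for each $d\geq 3$, volume $d$ occurs in only finitely many dimensions. Moreover, every symplectic circle action on a cohomology complex projective space or on a cohomology odd quadric has standard weights and Chern classes.

The main step is the inequality $\int_M x^n>2^{(n+1-r)/2}$, where $c_1(M)=rx$ and $2r\le n+1$. We obtain it by studying Floer cohomology along the whole flow of the action.
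\end{abstract}

\maketitle

\section{Introduction}

A manifold with small cohomology should have few symmetries, and those it has should look like linear ones. The best known form of this principle is Petrie's conjecture, which predicts that a homotopy $\CP^n$ with a circle action\footnote{All actions are non-trivial, and all manifolds are connected.} has standard Pontryagin classes \cite{P}.

Tolman proposed a symplectic version with a much weaker hypothesis \cite{T}. A compact symplectic $2n$-manifold $(M,\omega)$ has {\bf minimal even Betti numbers} if $b_{2i}(M)=1$ for $0\le i\le n$. The following problems were raised in \cite{T} and, in a somewhat wider setting, by Li and Tolman \cite{LT}.

\begin{questions}
Suppose that such a manifold admits a Hamiltonian circle action.
\begin{itemize}
\item[(a)] Must it have the integral cohomology groups of $\CP^n$?
\item[(b)] Which cohomology rings occur?
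\item[(c)] Does the ring determine the Chern classes?
\item[(d)] Are the weights those of a standard action?
\end{itemize}
\end{questions}

Two integers govern these questions. Rescale $\omega$ so that $x=[\omega]$ is a primitive integral class. The {\bf volume} $d$ and the {\bf index} $r$ of $M$ are defined by
$$ d=\int_M x^n \quad\text{and}\quad c_1(M)=rx\in H^2(M;\R).$$
The volume depends only on the cohomology ring.

The questions were answered in dimension six by Tolman \cite{T}. They were answered in dimension eight, for isolated fixed points, by Godinho--Sabatini and Jang--Tolman \cite{GS,JT}. Li and Tolman settled the case of two fixed components in every dimension \cite{LT}. For isolated fixed points and $r\geq n$, the answers follow from work of Hattori and Li \cite{Ha,L1}. In dimension ten, Li obtained results under assumptions on the largest weight, or on both the index and the volume \cite{L2,L3}. Beyond dimension eight, all of these results need information which the ring does not supply.

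Our first theorem assumes only a bound on the volume, and this bound grows exponentially with the dimension. Here $\Gt_2(\R^{n+2})$ is the Grassmannian of oriented two-planes, that is, the complex quadric.

\begin{theorem}\label{A}
Let the circle act in a Hamiltonian fashion on a compact symplectic $2n$-manifold $(M,\omega)$ with minimal even Betti numbers. Assume that $d\le 2^{(n+1)/4}$ or that $d\le 2$. Then the odd Betti numbers of $M$ vanish and, modulo torsion, one of the following holds:
\begin{itemize}
\item[(A)] $H^*(M;\Z)=\Z[x]/(x^{n+1})$ and $c(M)=(1+x)^{n+1}$;
\item[(B)] $n\geq 3$ is odd, $H^*(M;\Z)=\Z[x,y]/(x^{(n+1)/2}-2y,\,y^2)$, and $c(M)=(1+x)^{n+2}/(1+2x)$.
\end{itemize}
The dimensions and weights of the fixed components are those of a linear action on $\CP^n$ in case (A), and on $\Gt_2(\R^{n+2})$ in case (B).
\end{theorem}

Thus, in this range, all four questions are answered up to torsion. For example, suppose that $M$ has the integral cohomology ring of $\CP^n$, or of $\Gt_2(\R^{n+2})$ with $n$ odd. Then $d\le 2$, there is no torsion, and every symplectic circle action is Hamiltonian. So any such action forces the Chern classes and weights to be standard. At the other extreme, a manifold of volume $d\geq 3$ can occur only if $n+1<4\log_2 d$.

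Our second theorem is more precise. It uses an equivariant extension $\xt$ of $x$, and the list $a_0\le\dots\le a_n$ of critical values of the normalized moment map. Both are defined in \S\ref{background}.

\begin{theorem}\label{B}
Let the circle act in a Hamiltonian fashion on a compact symplectic $2n$-manifold $(M,\omega)$ with minimal even Betti numbers. Then one of the following holds:
\begin{itemize}
\item[(A)] $r=n+1$, $d=1$, and $c^{S^1}(M)=\prod_i(1+\xt+a_it)$;
\item[(B)] $r=n\geq3$ is odd, $d=2$, $a_{n-i}=-a_i$ for all $i$, and
$$c^{S^1}(M)=\frac{1+\xt}{1+2\xt}\prod_i(1+\xt+a_it);$$
\item[(C)] $2r\le n+1$ and $d>2^{(n+1-r)/2}$.
\end{itemize}
The equivariant Chern classes are taken with real coefficients. In cases (A) and (B), the odd Betti numbers vanish, and the weights are those of Examples~\ref{ex1} and \ref{ex2}, respectively.
\end{theorem}

\begin{example}\label{ex1}
Let the circle act diagonally on $\CP^n$, with critical values $a_0,\dots,a_n$. The weights at the component with value $a$ are the non-zero differences $a_j-a$.
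\end{example}

\begin{example}\label{ex2}
Let $n=2k-1\geq 3$, and let the circle act on $\R^{n+2}=\R\oplus\C^k$ with weights $b_1,\dots,b_k$. The induced action on $\Gt_2(\R^{n+2})$ has critical values $\pm b_1,\dots,\pm b_k$. The weights at the component with value $a$ are the non-zero differences $a_j-a$, except that if $a\ne0$ then one copy of $-2a$ is replaced by $-a$.
\end{example}

\begin{remark}
Case (C) does occur. The Fano threefolds $V_5$ and $V_{22}$ have $(n,r,d)=(3,2,5)$ and $(3,1,22)$; see \cite{T,Mc}. A coadjoint orbit of $G_2$ has $(n,r,d)=(5,3,18)$; see \cite{L2}. Without the circle action there is no gap: an odd-dimensional projective hypersurface of degree $d$ has minimal even Betti numbers and volume $d$.
\end{remark}

The inequality in (C) is the heart of the paper. To each time $\theta$ of the flow we attach $n+1$ real numbers, the {\em ages}, which are built from the fractional parts of $\theta$ times the weights. Floer theory identifies them with the successive minima of a norm on the coordinate ring of a plane curve. Since this ring is generated by $\xt$, the ages cannot spread far apart, and we get an upper bound on their variance for every $\theta$. We then integrate this bound against $d\theta/\theta^2$. The integral involves the weights only through certain products, and these are controlled by the cohomology ring.

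Several ingredients have precedents. Ginzburg and G\"urel compared actions and indices by means of quantum multiplication in their work on pseudo-rotations \cite{GG2}. Ritter and \v Zivanovi\'c used circle actions to filter the quantum cohomology of open manifolds \cite{RZ}. The idea of following successive minima along a flow comes from the parametric geometry of numbers \cite{SS}. At $\theta=0$ our variance is the one in the Libgober--Wood identity \cite{LW}. The treatment of large index adapts Hattori's method \cite{Ha}, and the intermediate range relies on the shift operators of \cite{GMP,LJ}.

We do not control torsion, and we do not treat the wider class of actions in \cite{LT}. Nor do we classify the manifolds in case (C).

\begin{question}
Does case (C) occur in infinitely many dimensions?
\end{question}

The paper is arranged as follows. We fix notation in \S2, and deduce Theorem~\ref{A} from Theorem~\ref{B} in \S3. In \S4 we study the action filtration, and in \S5 we bound the variance of the ages. We prove Theorem~\ref{B} for $2r\le n+1$ in \S6, and for $r\geq n$ in \S7. In \S8 we show that no other index occurs.

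\section{Background}\label{background}

From now on, the circle $S^1=\R/\Z$ acts on $(M,\omega)$ as in Theorem~\ref{B}, with moment map $\phi$, and $N=n+1$. Cohomology has complex coefficients unless others are indicated. A class in $H^{2k}$ is said to have {\bf degree} $k$, and $t$ is the generator of $H^2_{S^1}(\mathrm{point};\Z)$.

Let $F$ be a fixed component. Let $\cN_F$ be its normal bundle and $\Xi_F$ the multiset of weights on $\cN_F$. Let $\Gamma_F$ be the sum of these weights, and $\lambda_F$ the number of negative ones. Put
$$n_F=\tfrac12\dim F+1\quad\text{and}\quad a_F=\phi(F).$$
The class $\xt=[\omega-t\phi]$ restricts to $x-a_Ft$ on $F$, and the differences $a_F-a_{F'}$ are integers \cite[\S2]{LT}. Since $b_2(M)=1$, the class $c_1^{S^1}(M)-r\xt$ is a multiple of $t$. As $\Gamma_F$ is positive at the minimum and negative at the maximum, $r>0$. So we can translate $\phi$ to arrange that
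\begin{equation}\label{norm}
c_1^{S^1}(M)=r\xt,\quad\text{that is,}\quad \Gamma_F=-ra_F\ \text{ for all } F.
\end{equation}

The moment map is a perfect Morse--Bott function, and equivariant classes are determined by their restrictions to the fixed set. Minimality implies the following \cite[\S3]{T}; see also \cite[\S4]{LT}. Distinct fixed components have distinct moment values, and
$$H^{\even}(F)=\C[x]/(x^{n_F}),\qquad \lambda_F=\sum_{a_{F'}<a_F}n_{F'},\qquad \sum_Fn_F=N.$$
List the critical values as $a_0\le\dots\le a_n$, repeating $a_F$ exactly $n_F$ times. Let $F_i$ be the component with value $a_i$. Then
$$H^{\even}_{S^1}(M)=\C[\xt,t]/(A),\quad\text{where}\quad A=\prod_{i=0}^n(\xt+a_it).$$

Let $B_F$ be the multiset of non-zero differences $a_j-a_F$. It has as many negative elements as $\Xi_F$, and as many positive ones. Write $B_F^\pm$ and $\Xi_F^\pm$ for the positive and negative parts, and define
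$$D_F^\pm=\prod_{b\in B_F^\pm}b\ \Big/\prod_{w\in\Xi_F^\pm}w.$$
The next lemma is essentially contained in \cite[\S3]{T}.

\begin{lemma}\label{D}
The numbers $D_F^+$ and $D_F^-$ are positive integers which divide $d$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_F$, and let $M^\pm$ be the sublevel sets just above and just below $a_F$. Choose Morse functions on the fixed components, with a single local minimum on $F$. The resulting cell structure on $M$ has one cell of dimension $2\lambda$ and none of dimension $2\lambda-1$. So this cell is a cycle $Z$ which generates $H_{2\lambda}(M;\Z)$.

The class $\prod_{a_j<a_F}(\xt+a_jt)$ vanishes on the fixed set of $M^-$, and hence on $M^-$. Therefore, on $M^+$ it is a constant multiple of the Thom class of the negative normal bundle of $F$. Restricting to a point of $F$, we see that the constant is $D_F^-$. Thus $\langle x^\lambda,Z\rangle=\pm D_F^-$. So $D_F^-$ is an integer and $x^\lambda/D_F^-$ is an integral class. Multiplying this class by $x^{n-\lambda}$ shows that $D_F^-$ divides $d$. For $D_F^+$, reverse the action.
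\end{proof}

We also need a version in $K$-theory. Write the equivariant Chern roots of $\cN_F$ as $wt+\xi$, where $w\in\Xi_F$, and put $z=e^{-t}$. The following are one-sided analogues of Petrie's polynomials:
$$\psi_F^\pm=\prod_{b\in B_F^\pm}(1-z^be^{-x})\ \Big/\prod_{w\in\Xi_F^\pm}(1-z^we^{-\xi}).$$

\begin{lemma}\label{psi}
The function $\psi_F^\pm$ is a polynomial in $z^{\pm1}$ with coefficients in $H^{\even}(F)$. Its constant term is $1$, and its leading coefficient is invertible. Moreover, $|w|\le a_n-a_0$ for every weight $w$.
\end{lemma}

\begin{proof}
Let $L_j$ be an equivariant line bundle with first Chern class $\xt+a_jt$. The class $\prod_{a_j<a_F}(1-L_j^*)\in K_{S^1}(M)\otimes\Q$ vanishes on every fixed component below $F$. The $K$-theoretic Euler classes of the negative normal bundles are not zero divisors. So Kirwan's inductive argument shows that the class vanishes on $M^-$; compare \cite{HL}. Hence its restriction to $F$ is a multiple of the Euler class of the negative normal bundle. Thus $\psi_F^-$ is a Laurent polynomial, and the same holds for $\psi_F^+$ by symmetry.

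The claims about the extreme coefficients are clear from the definition. Finally, restrict to a point of $F$ and let $z$ be a primitive $|w|$th root of unity. This shows that $w$ divides some $b\in B_F$.
\end{proof}

\section{Using Theorem~\ref{B} to determine the cohomology ring}

\begin{proof}[Proof of Theorem~\ref{A}]
In case (C) of Theorem~\ref{B} we have $d>2^{(n+1)/4}$. We also have $n\geq2$, because the two-sphere has index $2$. Hence $n+1-r\geq2$ and $d>2$. So we must be in case (A) or (B). Setting $t=0$ gives the Chern classes.

Modulo torsion, $x^k$ is a positive integer $\ell_k$ times a generator of $H^{2k}(M;\Z)$. Clearly $\ell_k$ divides $\ell_{k+1}$, and Poincar\'e duality gives $\ell_k\ell_{n-k}=d$. If $d=1$, then every $\ell_k$ is $1$. If $d=2$, then $\ell_k=1$ for $2k<n$ and $\ell_k=2$ for $2k>n$. These are the rings in the statement.
\end{proof}

\section{The action filtration}\label{sec:floer}

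In this section there is no assumption on the index. Let $\{\tau\}$ denote the fractional part of $\tau$. For irrational $\theta$, define the {\bf ages} by
$$\alpha_i(\theta)=i-\lambda_{F_i}+\sum_{w\in\Xi_{F_i}}\{\theta w\},\qquad 0\le i\le n.$$
They are non-negative, and $\alpha_i(\theta)\to i$ as $\theta$ decreases to $0$. Our goal is to give them an algebraic meaning.

\subsection*{Floer theory on the Borel construction}

We work on a finite approximation to the Borel construction, so that only ordinary Floer theory is needed. Choose a large integer $K$ such that $K+1\equiv ra_0 \pmod r$. Let
$$M_K=M\times_{S^1}S^{2K+1}$$
be the symplectic reduction of $M\times\C^{K+1}$ at level $(K+1)/r$. Then $H^*(M_K)=H^*_{S^1}(M)/(t^{K+1})$. The symplectic class is the integral class $\xt+\frac{K+1}rt$, and $c_1(M_K)$ is $r$ times this class. So $M_K$ is monotone. The circle still acts on $M_K$, with moment map $\phi$. Its fixed components are the products $F\times\CP^K$, with moment values $a_F$ and weights $\Xi_F$.

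Let $QH=H^*(M_K)[q]$ be the quantum cohomology ring. A sphere of area $m$ is counted with $q^m$, so $q$ has degree $r$. For non-zero homogeneous $v\in QH[q^{-1}]$, let $\nu_\theta(v)$ be the spectral invariant of $v$ for the Hamiltonian $\theta\phi$. We use cohomological conventions. Thus the differential increases the action, multiplication by $q$ raises it by one, and for small $\theta$ the Floer complex is the Morse cochain complex of $\theta\phi$.

We use the following standard properties \cite[Chapter 12]{MS}. The function $\theta\mapsto\nu_\theta(v)$ is continuous. The number $\nu_0(v)$ is the largest $m$ such that $v\in q^mQH$. Finally, the spaces
$$\cF_\theta^Y=\operatorname{span}\{v\mid \nu_\theta(v)\geq Y\}$$
are graded $QH$-submodules of $QH[q^{-1}]$, and $q\cF^Y_\theta=\cF_\theta^{Y+1}$.

\begin{lemma}\label{local}
Let $\theta$ be irrational. Then the filtration $\cF_\theta$ jumps only at the values $Y=\theta a_F+m$, where $m\in\Z$. The graded piece at this value is isomorphic to $H^*(F\times\CP^K)$ as a module over $QH/q=H^*(M_K)$. Its generator has degree $rm-\sum_{w\in\Xi_F}\lfloor\theta w\rfloor$.
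\end{lemma}

\begin{proof}
The one-periodic orbits of $\theta\phi$ are the fixed points. The numbers $\theta a_F+m$ are their actions, and they are pairwise distinct. Consider a narrow window around one of these values. Floer trajectories in the window have small energy, so they stay close to $\Sigma=F\times\CP^K$. Hence the Floer cohomology of the window, together with its cap product, is the local Floer cohomology of $\Sigma$; see \cite{Po,GG1}.

By the equivariant neighborhood theorem, $\phi=a_F+\sum w\mu_w$ near $\Sigma$. Here the sum is over distinct weights, and $\mu_w\geq 0$ generates the rotation of the corresponding weight subbundle. Compose the flow with the local Hamiltonian loop generated by $-\sum\lfloor\theta w\rfloor\mu_w$. This preserves the local group and its cap product. It shifts the degree by the Maslov index of the loop, and it replaces $\theta\phi$ by $\sum\{\theta w\}\mu_w$ plus a constant.

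Now deform the coefficients $\{\theta w\}$ within $(0,1)$ to a small positive number. No new periodic orbit appears, so the local group does not change. At the end we have the Morse cohomology of a minimum along $\Sigma$, on which the cap product is the cup product. This identifies the local module and its degree.

Only finitely many windows contribute in each degree. Sum the dimensions of the local groups over $2r$ consecutive cohomological degrees. Since $\phi$ is perfect, the result is $\dim H^*(M_K)$, which is also the corresponding sum for $QH[q^{-1}]$. Hence all connecting maps in the exact sequences of the windows vanish, and the local groups are the graded pieces.
\end{proof}

\subsection*{The plane curve}

The quantum products $\xt^it^lq^m$ with $i\le n$ and $l\le K$ form a basis of $QH^{\even}$. So there is a homogeneous polynomial $P\in\C[\xt,t,q]$ of degree $N$, monic in $\xt$ and congruent to $A$ modulo $q$, such that the ring
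$$R=\C[\xt,t,q]/(P)$$
agrees with $QH^{\even}$ in degrees at most $K$. We need no other information about $P$, and we allow it to depend on $K$.

Let $\cO_F$ be the localization of $R$ at the prime ideal $(q,\xt+a_Ft)$. Then $t$ is a unit in $\cO_F$, and $\cO_F/q=\C(t)[\xt]/(\xt+a_Ft)^{n_F}$. Given a vector of integers $\m=(m_F)$, define
$$I(\m)=\{v\in R[q^{-1}]\mid v\in q^{m_F}\cO_F\ \text{ for all }F\}.$$
This is a graded $R$-module, and $I(m,\dots,m)=q^mR$. Write $I(\theta,Y)=I(\m)$ when $m_F=\lceil Y-\theta a_F\rceil$ for all $F$. Let $\m+1_F$ be the result of increasing $m_F$ by one.

The element $\gamma_F=\prod_{a_j\ne a_F}(\xt+a_jt)$ is a unit in $\cO_F$, and it lies in $q\cO_{F'}$ for $F'\ne F$. Therefore
\begin{equation}\label{rec}
I(\m+1_F)=\{v\in I(\m)\mid \gamma_Fv\in qI(\m)\}.
\end{equation}

\begin{proposition}\label{basis}
Fix a finite set $\Theta$ of irrational numbers. If $K$ is large enough, then for each $\theta\in\Theta$ there are homogeneous elements $e_0,\dots,e_n\in R[q^{-1}]$ with the following properties. Say that $q^me_i$ has {\bf action} $\theta a_i+m$.
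\begin{enumerate}
\item The degree of $q^me_i$ is $\alpha_i(\theta)+r(\theta a_i+m)$.
\item For every $Y$, the elements $q^me_i$ of action at least $Y$ form a basis of $I(\theta,Y)$ over $\C[t]$.
\item Modulo elements of larger action, $(\xt+a_it)e_i$ is $e_{i+1}$ if $F_{i+1}=F_i$, and is zero otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
The lines $Y=\theta a_F+m$ divide the $(\theta,Y)$-plane into chambers. By Lemma~\ref{local} and continuity, the graph of $\theta\mapsto\nu_\theta(v)$ lies in the union of these lines. So $\cF_\theta^Y$ depends only on the chamber. We consider only its even part.

Suppose that $(\theta,Y)$ lies in a chamber and that $Y>|\theta|\max|a_i|$. We claim that $\cF^Y_\theta=I(\theta,Y)$ in degrees at most $K-C$, where $C$ does not depend on $K$. This holds at $(0,-\frac12)$, where the two sides are $QH^{\even}$ and $R$. Join this point by a segment to a generic point of the given chamber. The segment crosses finitely many lines. Each crossing is upward and occurs at an irrational value of $\theta$.

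Consider a crossing of a line belonging to $F$, at which $\cF$ changes to $\cF'\subset\cF$. By Lemma~\ref{local}, the module $\cF'/q\cF$ has a filtration with one quotient $H^{\even}(F'\times\CP^K)$ for each $F'\ne F$. So it is killed by $\gamma_F$. On $\cF/\cF'\cong H^{\even}(F)[t]/(t^{K+1})$, multiplication by $\gamma_F$ is injective in degrees at most $K-N$. In these degrees, therefore,
$$\cF'=\{v\in\cF\mid \gamma_Fv\in q\cF\}.$$
The claim follows by induction from \eqref{rec}.

Now fix $\theta\in\Theta$, and fix one value $Y=\theta a_F+m$ for each $F$, with $m$ large. The corresponding graded piece of $I(\theta,\cdot)$ embeds in $q^m\cO_F/q^{m+1}\cO_F$. So it is a torsion-free graded $\C[t]$-module of rank at most $n_F$. By the claim and Lemma~\ref{local}, it agrees with $H^{\even}(F)[t]$, suitably shifted, in degrees at most $K-C$. If $K$ is large, it follows that it is free on $1,x,\dots,x^{n_F-1}$.

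For $F_i=F$, let $q^me_i$ be a homogeneous lift of $x^{i-\lambda_F}$. This gives (3), and (1) follows from Lemma~\ref{local} and \eqref{norm}. Multiplication by $q$ gives bases of all the other graded pieces. Since $I(\theta,Y)$ vanishes in any fixed degree when $Y$ is large, (2) follows.
\end{proof}

\begin{lemma}\label{continuous}
The multiset $\{\alpha_0(\theta),\dots,\alpha_n(\theta)\}$ extends to a continuous function of $\theta\in\R$.
\end{lemma}

\begin{proof}
Let $\theta_0$ be rational, and let $(\theta_0,Y_0)$ be a point on one of the lines. Let $I\supset I'$ be the modules attached to the chambers directly below and directly above this point. Apply Proposition~\ref{basis} to two irrational numbers close to $\theta_0$, one on each side. We get two homogeneous $\C[t]$-bases of $I/I'$. Their degrees are the numbers $\alpha_i(\theta_0-0)+rY_0$ and $\alpha_i(\theta_0+0)+rY_0$, respectively, where $i$ runs over the indices with $\theta_0a_i\equiv Y_0\pmod 1$. So these two multisets agree.
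\end{proof}

The polynomial $P$ might be reducible. The next lemma controls its factors. From now on, we always include in $\Theta$ a pair $\pm\theta_1$ with $\theta_1>N^2+rN$.

\begin{lemma}\label{factor}
Let $E\subset R[q^{-1}]$ be a graded ideal whose quotient is torsion-free over $\C[t,q^{\pm1}]$. Let $n'$ be its rank, and let $n''=N-n'$. Write the characteristic polynomial of $\xt$ on $E$, modulo $q$, as $\prod_F(T+a_Ft)^{n'_F}$. Then:
\begin{enumerate}
\item $E\cap I(\m)$ is free over $\C[t,q]$, and the degrees of a homogeneous basis sum to $\frac12n'(n+n'')+r\sum_Fn'_Fm_F$;
\item $\sum_Fn'_Fa_F=0$.
\end{enumerate}
In particular, $\sum_ia_i=0$.
\end{lemma}

\begin{proof}
By Gauss's lemma, $E=P''R[q^{-1}]$ for a monic homogeneous factor $P''$ of $P$ of degree $n''$. Then $E\cap R=P''R$ has a basis in degrees $n'',\dots,n$. This proves (1) for $\m=0$.

Put $E_\m=E\cap I(\m)$. The quotient $E_\m/E_{\m+1_F}$ is a finitely generated graded $\C[t]$-module, and it embeds in $q^{m_F}\cO_F/q^{m_F+1}\cO_F$. So it is free, and $\xt+a_Ft$ acts nilpotently on it. Pass from $E_\m$ to $qE_\m$ by raising each coordinate of $\m$ once, starting with $m_F$. Lifts of bases of the successive quotients form a $\C[t,q]$-basis of $E_\m$. Computing the characteristic polynomial in this basis, we see that the first quotient has rank $n'_F$. Multiplying the first $n'_F$ basis vectors by $q$ gives a basis of $E_{\m+1_F}$. This proves (1).

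Take $\theta=\pm\theta_1$ and $m_F=\lceil-\theta a_F\rceil$. By Proposition~\ref{basis}, $I(\m)=I(\theta,0)$ has no elements of negative degree. Hence (1) gives
$$0\le N^2+rN-\theta\sum_Fn'_F\,ra_F.$$
The sum is an integer, and the inequality holds for both signs of $\theta$. So the sum is zero. The last claim is the case $E=R[q^{-1}]$.
\end{proof}

\section{The variance of the ages}

Let $\rho\in\R^N$ be the vector with entries $\rho_i=i-\frac n2$, and define
$$V(\theta)=\sum_{i=0}^n\Big(\alpha_i(\theta)-\frac n2\Big)^2 .$$
By Lemma~\ref{continuous}, $V$ is continuous and $V(0)=|\rho|^2$. Let $\|\tau\|$ be the distance from $\tau$ to the nearest integer, and put $u(\tau)=\{\tau\}(1-\{\tau\})$. The following estimate is the main result of this section.

\begin{proposition}\label{variance}
Assume that $2r\le N$. Then, for every $\theta\in\R$,
$$\frac{V(0)-V(\theta)}r\ \geq\ \sum_{i<j}u\big(\theta(a_j-a_i)\big)+\Big(1-\frac rN\Big)\sum_{i<j}\big\|\theta(a_j-a_i)\big\|^2 .$$
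\end{proposition}

\begin{proof}
By continuity, we may assume that $\theta$ is irrational. Put $s=r/N\le\frac12$. For a subset $J\subset\{0,\dots,n\}$, write $n'=|J|$ and $n''=N-n'$.

\smallskip
{\em Step 1: choice of a basis.}
Choose integers $m_i$ and a real number $c$ which minimize $\sum y_i^2$, where $y_i=\theta a_i+m_i-c$. Then $\sum y_i=0$. If we add one to $m_i$ for all $i\in J$ and readjust $c$, then $\sum y_i^2$ changes by $2\sum_Jy_i+n'n''/N$. Hence
\begin{equation}\label{voronoi}
\sum_{i\in J}y_i\geq-\frac{n'n''}{2N}\quad\text{for all }J .
\end{equation}
In other words, $y$ is a convex combination of permutations of $\rho/N$. In particular $|y_i|<\frac12$, so $m_i$ depends only on $F_i$.

By Proposition~\ref{basis}, the elements $v_i=q^{m_i}e_i$ form a $\C[t,q]$-basis of $I(\m)=I(\theta,c-\frac12)$. Up to a common additive constant, the degree of $v_i$ is
$$k_i=\alpha_i(\theta)-\frac n2+ry_i .$$
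Suppose that the $v_i$ with $i\in J$ span an $\xt$-invariant submodule. By Proposition~\ref{basis}(3), the number $n'_F$ of Lemma~\ref{factor} is the number of $i\in J$ with $F_i=F$. So that lemma and Proposition~\ref{basis}(1) give
\begin{equation}\label{invariant}
\sum_{i\in J}\Big(\alpha_i(\theta)-\frac n2\Big)=\frac{n'n''}2 .
\end{equation}
Taking $J$ to be the whole set, we see that $\sum k_i=0$.

Renumber the basis so that $y_0\le\dots\le y_n$, keeping the old order among equal values. Write $\xt v_i=\sum_jX_{ji}v_j$. Then $X_{ji}\in\C[t,q]$ is homogeneous of degree $k_i+1-k_j$, and
\begin{equation}\label{triangular}
q\ \text{ divides }\ X_{ji}\quad\text{whenever } j<i .
\end{equation}

\smallskip
{\em Step 2: reordering.}
Put $z=\rho-k$. If $z_{i+1}<z_i$, then $k_{i+1}>k_i+1$, and so $X_{i+1,i}=0$. We can then exchange $v_i$ and $v_{i+1}$ without violating \eqref{triangular}. The exchange replaces the pair $(z_i,z_{i+1})$ by $(z_{i+1}-1,z_i+1)$. So the old vector $z$ is a convex combination of permutations of the new one.

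Each exchange reduces the number of pairs $i<j$ with $k_i<k_j$, so the process stops. At the end we have a permutation $k^*$ of $k$ such that $z^*=\rho-k^*$ is non-decreasing. Moreover, $z$ is a convex combination of permutations of $z^*$. By \eqref{voronoi} and the rearrangement inequality,
\begin{equation}\label{rearrange}
\langle z,y\rangle\le\frac1N\langle z^*,\rho\rangle .
\end{equation}

\smallskip
{\em Step 3: there are no large gaps.}
In this step the basis is numbered in its final order. Put $\beta=k^*-s\rho$. If $X_{ji}\ne0$ and $j>i$, then $k^*_j\le k^*_i+1$. If $X_{ji}\ne0$ and $j<i$, then $k^*_j\le k^*_i+1-r$ by \eqref{triangular}, while $s(i-j)\le r-s$. In both cases,
$$\beta_j\le\beta_i+1-s .$$

Sort the $\beta_i$ by size. We claim that consecutive values differ by at most $1-s$. If not, let $J$ index the values below a larger gap. Then the $v_i$ with $i\in J$ span an invariant submodule. Using \eqref{invariant}, \eqref{voronoi}, and the bound $\sum_J\rho_i\le n'n''/2$, we find
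$$\sum_{i\in J}\beta_i\geq\frac{n'n''}2\,(1-s-s)\geq0 .$$
This is impossible, because $\sum\beta_i=0$ and the entries in $J$ are strictly smaller than all the others. This proves the claim. Comparing all pairwise differences, we conclude that $|\beta|^2\le(1-s)^2|\rho|^2$.

\smallskip
{\em Step 4: conclusion.}
Since $\beta=(1-s)\rho-z^*$, the last inequality says that $|z^*|^2\le2(1-s)\langle\rho,z^*\rangle$. Return to the numbering of Step 1. By \eqref{rearrange},
$$|\rho|^2-|k|^2=2\langle\rho,z^*\rangle-|z^*|^2\geq2s\langle\rho,z^*\rangle\geq2r\langle\rho-k,y\rangle .$$
Hence $V(\theta)=|k-ry|^2\le|\rho-ry|^2$. For $i<j$, put $\delta_{ij}=y_j-y_i\in[0,1)$. Then
\begin{align*}
\frac{V(0)-V(\theta)}r&\geq2\langle\rho,y\rangle-r|y|^2=\sum_{i<j}\big(\delta_{ij}-s\delta_{ij}^2\big)\\
&=\sum_{i<j}\big(u(\delta_{ij})+(1-s)\delta_{ij}^2\big).
\end{align*}
Modulo $1$ and up to sign, the $\delta_{ij}$ are the numbers $\theta(a_j-a_i)$ in some order. Since $u$ is even and periodic, and $\delta_{ij}\geq\|\delta_{ij}\|$, the proposition follows.
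\end{proof}

\section{Proof of Theorem~\ref{B} for small index}

We now integrate Proposition~\ref{variance}. Define
$$g(\theta)=\sum_Fn_Fa_F\Bigg(\sum_{b\in B_F}\frac{u(\theta b)}b-\sum_{w\in\Xi_F}\frac{u(\theta w)}w\Bigg).$$

\begin{lemma}\label{g}
We have
\begin{gather*}
g(\theta)=\frac{V(0)-V(\theta)}r-\sum_{i<j}u\big(\theta(a_j-a_i)\big),\quad\text{and}\\
\int_0^\infty g(\theta)\,\frac{d\theta}{\theta^2}=\sum_Fn_Fa_F\log\frac{D_F^-}{D_F^+}.
\end{gather*}
\end{lemma}

\begin{proof}
Away from a discrete set, $\alpha_i$ has derivative $\Gamma_{F_i}$. Moreover,
$$\sum_{F_i=F}\Big(\alpha_i-\frac n2\Big)=n_F\sum_{w\in\Xi_F}\Big(\{\theta w\}-\frac12\Big),$$
and $u'(\tau)=1-2\{\tau\}$. Since $V$ is continuous, it follows that
$$V(0)-V(\theta)=\sum_Fn_F\Gamma_F\sum_{w\in\Xi_F}\frac{u(\theta w)}w .$$
In the definition of $g$, the two terms coming from a pair $i<j$ with $a_i\ne a_j$ add up to $-u(\theta(a_j-a_i))$. Together with \eqref{norm}, this proves the first formula.

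The function $u(\tau)/\tau$ tends to $1$ as $\tau$ decreases to $0$, and to $0$ as $\tau\to\infty$. So for positive $b$ and $w$, Frullani's formula gives
$$\int_0^\infty\Big(\frac{u(\theta b)}b-\frac{u(\theta w)}w\Big)\frac{d\theta}{\theta^2}=\log\frac wb .$$
If $b$ and $w$ are both negative, the integral is $\log(b/w)$. To get the second formula, match $B_F^+$ with $\Xi_F^+$ and $B_F^-$ with $\Xi_F^-$ in any way.
\end{proof}

\begin{proposition}\label{small}
If $2r\le N$, then $d>2^{(N-r)/2}$.
\end{proposition}

\begin{proof}
Proposition~\ref{variance} and Lemma~\ref{g} imply that
\begin{equation}\label{pointwise}
g(\theta)\geq\Big(1-\frac rN\Big)\sum_{i<j}\big\|\theta(a_j-a_i)\big\|^2 .
\end{equation}
This inequality is strict on an interval. Indeed, let $H=a_n-a_0$. If $0<\theta<1/H$, then $|\theta w|<1$ for every weight, by Lemma~\ref{psi}. Using \eqref{norm} and $\sum a_i=0$, we find
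$$g(\theta)=\theta^2(N-r)\sum_ia_i^2=\Big(1-\frac rN\Big)\sum_{i<j}\theta^2(a_j-a_i)^2 .$$
So \eqref{pointwise} is strict for $\frac1{2H}<\theta<\frac1H$.

Next,
$$\int_0^\infty\|\tau\|^2\,\frac{d\tau}{\tau^2}=\int_0^{1/2}\frac{\pi^2\tau^2}{\sin^2\pi\tau}\,d\tau=\log2 .$$
Integrating \eqref{pointwise} against $d\theta/\theta^2$ therefore gives
$$\sum_Fn_Fa_F\log\frac{D_F^-}{D_F^+}>\Big(1-\frac rN\Big)\log2\,\sum_{i<j}(a_j-a_i).$$
By Lemma~\ref{D}, the left side is at most $\log d\cdot\sum|a_i|$. Since $Na_i=\sum_j(a_i-a_j)$, we have $\sum|a_i|\le\frac2N\sum_{i<j}(a_j-a_i)$. Hence $2\log d>(N-r)\log2$.
\end{proof}

\section{The case that the index is at least $n$}

For isolated fixed points, the next proposition is known \cite{Ha,L1}. We give a proof which allows arbitrary fixed components.

\begin{proposition}\label{large}
If $r\geq n$, then case (A) or (B) of Theorem~\ref{B} holds, including the claims about odd Betti numbers and weights.
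\end{proposition}

\begin{proof}
Choose a line bundle with first Chern class $x$. Let $\chi_k(z)$ be the equivariant index of the Dolbeault--Dirac operator twisted by its $k$th power, multiplied by the power of $z$ for which the fixed point formula reads
$$\chi_k(z)=\sum_Fz^{ka_F}\int_F\frac{e^{kx}\td(F)}{\prod_{w\in\Xi_F}(1-z^we^{-\xi})}.$$
This is a finite sum of rational powers of $z$. Let $\Gamma_F^+$ and $\Gamma_F^-$ be the sums of the absolute values of the positive and the negative weights at $F$. Then $ra_F=\Gamma_F^--\Gamma_F^+$. The term of $F$ is $O(z^{ka_F+\Gamma_F^-})$ as $z\to0$, and $O(z^{ka_F-\Gamma_F^+})$ as $z\to\infty$. Hence $\chi_k=0$ for $-r<k<0$, while $\chi_0$ and $\chi_{-r}$ are constant. So $\chi_0$ is the Todd genus $\tau\in\Z$, and the Riemann--Roch formula gives $\chi_{-r}=(-1)^n\tau$.

The term of $F$ is $z^{ka_F}$ times a polynomial in $k$ of degree less than $n_F$. A sequence of this form is determined by $N$ consecutive values. Since $\chi_k(1)$ is a polynomial with leading term $dk^n/n!$, it follows that $r\le N$. Put $\varepsilon=N-r\in\{0,1\}$.

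Let $h_k$ be the corresponding sequence for the action on $\CP^n$ with critical values $a_i$. Since $\sum a_i=0$, we have $h_0=1$, $h_{-N}=(-1)^n$, and $h_k=0$ in between. Comparing the values for $-n\le k\le0$, we get
$$\chi_k=\tau(h_k+\varepsilon h_{k-1}).$$
In particular $d=2^\varepsilon\tau$, and so $\tau\geq1$. Now compare the terms of $F$ on the two sides. As $x$ generates $H^{\even}(F)$, the product $\psi_F^+\psi_F^-$ equals
$$(1+z^{-a_F}e^{-x})^\varepsilon$$
times a unit which does not depend on $z$.

By Lemma~\ref{psi}, the highest power of $z$ in this product is that of $\psi_F^+$, and the lowest is that of $\psi_F^-$. So if $\varepsilon=0$ or $a_F=0$, then $\psi_F^\pm=1$. Otherwise, one of the two polynomials is $1$, and the other is
$$1+z^{-a_F}e^{-x}=\frac{1-z^{-2a_F}e^{-2x}}{1-z^{-a_F}e^{-x}} .$$
Take logarithms and compare powers of $z$. By induction on $|w|$, this determines the Chern character of each weight subbundle of $\cN_F$. The result is that $\ch^{S^1}(\cN_F)$ is the part of non-zero weight in the restriction to $F$ of
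$$T=\sum_je^{\xt+a_jt}-1+\varepsilon\big(e^{\xt}-e^{2\xt}\big).$$
In particular, the weights are given by the rules in Examples~\ref{ex1} and \ref{ex2}.

For $k\geq1$, let $\Delta$ be the part of degree $k$ of $\ch^{S^1}(M)-T$. Its restriction to each $F$ is a multiple of $x^k$. If $k\geq n_F$ for all $F$, then $\Delta=0$. If $k<n_F$ for some $F$, then restriction to this $F$ is injective in degree $k$. So $\Delta$ is a multiple of $(\xt+a_Ft)^k$. Evaluating at a point of another component, we again get $\Delta=0$. This proves the formulas for $c^{S^1}(M)$.

Thus the Euler characteristic $\int_Mc_n(M)$ is $\tau$ times that of $\CP^n$ if $\varepsilon=0$, and $\tau$ times that of the quadric if $\varepsilon=1$. The quadric has Euler characteristic $N$ for odd $n$, and $N+1$ for even $n$. On the other hand, the Euler characteristic of $M$ is $N$ minus the sum of the odd Betti numbers. So $\tau=1$ and the odd Betti numbers vanish. If $\varepsilon=1$, then $n$ is odd, and $n\ne1$ because $d=2$.

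Finally, let $\varepsilon=1$. The part of degree $N$ in our formula for $c^{S^1}(M)$ is $\frac12\big(A(\xt,t)+A(-\xt,t)\big)$. It must vanish modulo $A$, so $a_{n-i}=-a_i$. Since both $2a_i$ and $na_i$ are integers, so is $a_i$. Hence the $a_i$ are the critical values of an action as in Example~\ref{ex2}.
\end{proof}

\section{The case of intermediate index}

It remains to exclude the range $N/2<r<n$. Here we use the equivariant quantum product $*$ on $H^*_{S^1}(M)[p]$. The variable $p$ has degree one, and a sphere of Chern number $k$ is counted with $p^k$. The following is the case of the circle in \cite[Theorems 1.1 and 1.2]{GMP}; see also \cite{LJ}. The signs in the statement can be changed by replacing $\hbar$ with $-\hbar$, or $\mathbb S$ with its inverse.

\begin{proposition}[Gonz\'alez--Mak--Pomerleano]\label{shift}
Let the circle act in a Hamiltonian fashion on a compact, positively monotone symplectic manifold $M$. Let $\hbar$ be a variable of degree one. Then there is a degree-preserving $\C[p^{\pm1},\hbar]$-linear automorphism $\mathbb S$ of $H^*_{S^1}(M)[p^{\pm1},\hbar]$ which satisfies $\mathbb S\,t=(t+\hbar)\,\mathbb S$ and commutes with the quantum connection $\hbar p\partial_p+c_1^{S^1}(M)\,*$.
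\end{proposition}

Put $y=c_1^{S^1}(M)$. The even part of the equivariant quantum ring is $\C[y,t,p]/(Q)$, where $Q$ is homogeneous of degree $N$ and monic in $y$. It is a polynomial in $p^r$, and
$$Q|_{p=0}=A_0:=\prod_F(y-\Gamma_Ft)^{n_F}.$$
We write a dot for $p\partial_p$, and subscripts for partial derivatives. The first claim of the next lemma is an explicit form of the Lagrangian property found in \cite{GMP}.

\begin{lemma}\label{seidel}
There is a homogeneous $\sigma\in\C[y,t,p^{\pm1}]$ of degree zero, invertible modulo $Q$, such that
\begin{equation}\label{poisson}
\sigma Q_t\equiv\sigma_y\dot Q-\dot\sigma Q_y\pmod Q .
\end{equation}
Moreover, if $\Gamma_F=0$ for some $F$, then after setting $t=1$ the element $\sigma$ lies in the subring $\cO=\C[[y,p]]/(Q)$ of $\cO[p^{-1}]$.
\end{lemma}

\begin{proof}
Use the cup powers $1,y,\dots,y^n$ as a basis. Let $X$ be the matrix of $y\,*$, and let $\Sigma=\Sigma_0+\hbar\Sigma_1+\cdots$ be the matrix of $\mathbb S$. Proposition~\ref{shift} says that
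$$\hbar\dot\Sigma+X(t)\,\Sigma=\Sigma\,X(t+\hbar).$$
So $\Sigma_0$ commutes with $X$. Since $1$ is a cyclic vector, $\Sigma_0=\sigma(X)$ for a unit $\sigma$ of degree zero. The next order in $\hbar$ gives $\dot\Sigma_0+[X,\Sigma_1]=\Sigma_0X_t$. Multiply this by an arbitrary polynomial $f(X)$ and take the trace.

Let $\Res$ denote the coefficient of $y^{-1}$ in the expansion at infinity. Then $\tr f(X)=\Res(fQ_y/Q)$. If $\partial$ is $\partial_t$ or $p\partial_p$, then $\tr(f(X)\,\partial X)=-\Res(f\,\partial Q/Q)$. Therefore
$$\Res\big(f\,(\dot\sigma Q_y-\sigma_y\dot Q+\sigma Q_t)/Q\big)=0\quad\text{for all }f .$$
This is \eqref{poisson}.

At $p=0$ and after inverting $t$, the matrix $X$ splits into blocks $\Gamma_Ft+\mathsf n_F$, where $\mathsf n_F$ is a constant nilpotent matrix. The $\Gamma_F$ are distinct. So we can solve, order by order in $p$, for an invertible matrix $G$ over $\C[t^{\pm1}][[\hbar,p]]$ such that $\hbar\dot G+XG=GY$, where $Y$ is block diagonal and has these blocks at $p=0$.

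Suppose that $\Gamma_F=0$, and let $U$ be the diagonal block of $G(t)^{-1}\Sigma\,G(t+\hbar)$ which belongs to $F$. It satisfies $\hbar\dot U+Y_F(t)U=UY_F(t+\hbar)$. If $p^kU_k$ is its lowest term, then $k\hbar U_k+[\mathsf n_F,U_k]=0$. Since $\mathsf n_F$ is nilpotent, $k=0$. Now set $\hbar=0$ and $t=1$. Then $U$ is multiplication by $\sigma$ on $\cO[p^{-1}]$, and we have shown that it preserves $\cO$.
\end{proof}

\begin{proposition}\label{middle}
The index does not satisfy $N/2<r<n$.
\end{proposition}

\begin{proof}
Suppose that it does. Then $Q=A_0-p^rB$, where $B\in\C[y,t]$ is homogeneous of degree $e=N-r\geq2$.

First set $p=1$. By Euler's identity, \eqref{poisson} says that the vector field
$$(\sigma+t\sigma_y)\,\partial_t-t\sigma_t\,\partial_y$$
preserves the ideal $(Q)$. The curve $Q=0$ passes through the origin, where the vector field is a non-zero multiple of $\partial_t$. Straighten the vector field. We see that, near the origin, $Q$ is a unit times $\zeta^m$, where $\zeta=0$ is a smooth curve tangent to the $t$-axis. The exponent $m$ is the order of vanishing of $Q(y,0,1)$ at $y=0$, so $m\geq e\geq2$.

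Thus exactly one irreducible factor of $Q$ vanishes at the origin, and it has multiplicity $m$. A repeated factor also divides $\dot Q=-rp^rB$, so it divides $A_0$. Hence it is one of the lines $y-\Gamma_Ft$, and the tangency shows that $\Gamma_F=0$. Since $A_0\ne y^N$, we conclude that
$$Q=y^e\big(A_1(y,t)-cp^r\big),\quad\text{where } c\ne0,\ \deg A_1=r,\ \text{and } A_1\ne y^r .$$

Modulo $y^2$, we have $\sigma=f_0(t/p)+f_1(t/p)\,y/p$ for some polynomials $f_0$ and $f_1$. From now on, set $t=1$. By the last claim of Lemma~\ref{seidel}, $f_0$ is constant and $f_1=0$. So $\sigma=f_0+y^2h$, where $f_0\ne0$ and $h$ is regular wherever $p\neq 0$. Since $\cO/y^2$ has no $p$-torsion, we also have $\sigma-f_0\in y^2\cO$.

Take a branch of the curve $A_1=cp^r$ at a point where $y=0$. By the previous paragraph, the order of $\sigma-f_0$ on this branch is at least twice the order of $y$. On the other hand, Euler's identity turns \eqref{poisson} into
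$$(\sigma+\sigma_y)\dot Q+(y\sigma-\dot\sigma)Q_y\equiv0\pmod Q .$$
Along the branch, this says that
$$\frac{d\sigma}\sigma=y\,\frac{dp}p-dy=\Big(\frac{yA_1'}{rA_1}-1\Big)dy .$$
At $y=0$ the coefficient of $dy$ is $k/r-1$, where $k<r$ is the order of $A_1(y,1)$ at $0$. This is not zero, so $\sigma-f_0$ and $y$ have the same order on the branch. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Proposition~\ref{middle}, either $r\geq n$ or $2r\le n+1$. Apply Proposition~\ref{large} in the first case and Proposition~\ref{small} in the second.
\end{proof}

\end{document}
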